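# Forms on Berkovich spaces with the classical Hodge diamond

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gubler, Jell and Rabinoff enlarged the sheaf of smooth forms on a Berkovich space to a sheaf of weakly smooth forms, whose Dolbeault cohomology satisfies Poincaré duality on curves. When the residue field embeds in $\mathbb C$, we enlarge it further by allowing coefficients in the cohomology of the strata of a special fiber. For every smooth projective variety $X$, the resulting Dolbeault groups have the dimensions of the groups $H^q(X,\Omega^p_X)$. They satisfy Poincaré duality, the Künneth formula and the hard Lefschetz theorem, and the $d'd''$-lemma holds. In positive residue characteristic, no enlargement satisfying the formula of Stokes can have these dimensions.

## 1. Introduction

At an Archimedean place, Arakelov theory rests on the Hodge theory of compact Kähler manifolds. One would like to have forms with an equally good cohomology at the other places. Chambert-Loir and Ducros [CLD] defined a sheaf $\mathcal A_{\rm sm}^{\bullet,\bullet}$ of smooth forms on Berkovich spaces, but its Dolbeault cohomology can be infinite dimensional already for projective curves [Je].

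Gubler, Jell and Rabinoff [GJR] used harmonic tropicalizations to construct the larger sheaf $\mathcal A^{\bullet,\bullet}$ of weakly smooth forms. For a smooth projective curve it gives the Hodge diamond $(1,b,b,1)$, where $b$ is the first Betti number of the Berkovich space, and Poincaré duality holds [GJR2]. Their finiteness and duality theorems are confined to curves. Moreover, $b$ may be smaller than the genus, and the Künneth formula fails for products of curves [GJR, §13].

We construct a larger sheaf which removes these restrictions in residue characteristic zero. Unless stated otherwise, $K$ is a complete, algebraically closed, non-trivially valued non-Archimedean field with residue field $\mathbb C$. Its value group is arbitrary.

### 1.1. Enriched Forms

Sections 3 and 4 are devoted to the following construction.

**Theorem 1.2.** *Every good strictly $K$-analytic space $X$ carries a sheaf $\mathcal E^{\bullet,\bullet}$ of bigraded $\mathbb C$-algebras, with an alternating product and anticommuting differentials $d',d''$, which has the following properties.*

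1. *There are functorial pull-backs along all morphisms (Proposition 4.4 and 4.7).*
2. *The weakly smooth forms are a subsheaf of bigraded differential algebras, compatibly with pull-back (Proposition 4.6 and 4.7).*
3. *The Lagerberg involution extends to an antilinear involution $J$ of $\mathcal E$ with $Jd'=d''J$ (Proposition 4.4).*
4. *If $X$ is smooth and separated of pure dimension $d$, then the integral of weakly smooth forms extends to $\mathcal E^{d,d}_c(X)$ and vanishes on $d'\mathcal E_c(X)+d''\mathcal E_c(X)$ (Propositions 4.5 and 4.6).*

We call the sections of $\mathcal E$ *enriched forms*.

### 1.3. Dolbeault Cohomology

For a variety $X$ over $K$, let $H^{p,q}_{\mathcal E}(X)$ be the $q$-th cohomology group of $(\mathcal E^{p,\bullet}(X^{\rm an}),d'')$. Our main result is proved in Sections 5 and 6. It makes no assumption on the dimension or the reduction of $X$.

**Theorem 1.4.** *Let $X$ be a smooth projective variety of dimension $d$ over $K$.*

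1. *For all $p,q$, we have*
$$\dim_{\mathbb C}H^{p,q}_{\mathcal E}(X)=\dim_KH^q(X,\Omega_X^p).$$
2. *Integration gives a perfect pairing $H^{p,q}_{\mathcal E}(X)\times H^{d-p,d-q}_{\mathcal E}(X)\to\mathbb C$.*
3. *For every smooth projective variety $X'$, the product map $H_{\mathcal E}(X)\otimes H_{\mathcal E}(X')\to H_{\mathcal E}(X\times X')$ is bijective.*
4. *For an ample line bundle $L$ and $p+q\le d$, multiplication by $c_1(L)^{d-p-q}$ is an isomorphism $H^{p,q}_{\mathcal E}(X)\to H^{d-q,d-p}_{\mathcal E}(X)$.*
5. *In $\mathcal E(X^{\rm an})$, we have*
$$\ker d'\cap\ker d''\cap(\operatorname{im}d'+\operatorname{im}d'')=\operatorname{im}d'd''.$$
*The involution $J$ induces antilinear isomorphisms $H^{p,q}_{\mathcal E}(X)\cong H^{q,p}_{\mathcal E}(X)$.*

In Section 7, we apply this to curves and abelian varieties.

### 1.5. Other Ground Fields

Let $K_0$ be a non-trivially valued non-Archimedean field whose residue field embeds in $\mathbb C$. Then $K_0$ has an extension $K$ as above. Base change is injective on weakly smooth forms and preserves their integrals. Hence the direct image of $\mathcal E$ under $X_K\to X$ enlarges the weakly smooth forms over $K_0$, and its Dolbeault numbers are again the Hodge numbers.

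The restriction on the residue characteristic cannot be removed. We prove the following in Section 8.

**Theorem 1.6.** *Let $K$ be complete, algebraically closed and non-trivially valued, of positive residue characteristic. There is an abelian surface $X$ over $K$ with the following property. Let $(F^{\bullet,\bullet},d'')$ be a bigraded differential algebra over a field containing $\mathbb R$, with $\mathcal A_{\rm sm}(X^{\rm an})$ as a differential subalgebra. Suppose that $\int_X$ extends to a linear form on $F^{2,2}$ vanishing on $d''F^{2,1}$. Then*
$$\dim H^{1,1}(F)\ge6>4=\dim_KH^1(X,\Omega^1_X).$$

Consider an algebraically closed ground field whose residue field has at most the cardinality of the continuum. By the two theorems, an enlargement satisfying the formula of Stokes and Theorem 1.4(1) exists if and only if the residue characteristic is zero.

### 1.7. Earlier Work and Method

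We identify $H_{\mathcal E}(X)$ with the weight-graded algebra of a limit mixed Hodge structure [St76]. The weight zero part was interpreted on $X^{\rm an}$ by Berkovich [Be09]. The closest earlier comparisons are [IKMZ], [AAPS] and [Mik2]. They concern a fixed tropicalization whose strata have only tropical cohomology, so that the limit is of Hodge–Tate type. Hodge theory for smooth projective tropical varieties is developed in [AP], and a tropical intersection homology with Poincaré duality in [Mik1].

Classes on special fibers were used as forms by Bloch, Gillet and Soulé [BGS]. Our differentials are modelled on those of the $\delta$-forms of Gubler–Künnemann [GK] and Mihatsch [Mih], with Gysin maps in the boundary term. The comparison uses Morgan's algebra [Mo], the Thom–Whitney construction of Navarro Aznar [NA] (see also [Fu]), and Steenbrink's Koszul complexes [St95]. The monodromy operator extends that of Liu [Liu]. Theorem 1.6 is in the spirit of Serre's supersingular obstruction to a real Weil cohomology.

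The local Poincaré lemma of [GJR] does not hold for enriched forms. This is forced by Theorem 1.4(1), as we explain in Remark 7.2. We do not treat currents or the Poincaré–Lelong formula.

## 2. Prerequisites

**2.1. Notation.** We write $v=-\log|\cdot|$ and $\Gamma=v(K^\times)$, and $K^\circ$ denotes the valuation ring. Smooth analytic spaces have no boundary. We use piecewise linear (PL) functions, their residue line bundles, harmonic functions and graded residue fields as in [GJR]. Tensor products of graded algebras follow the Koszul sign rule.

**2.2. Complex Varieties.** For a smooth proper complex variety $Z$, let $H(Z)=H^*(Z,\mathbb C)$, bigraded by the Hodge decomposition. We use the normalizations of algebraic de Rham cohomology. Thus $c_1(L)$ is purely imaginary, the Gysin map of a smooth divisor $D$ sends $1$ to $c_1(\mathcal O(D))$, and $\deg\colon H(Z)\to\mathbb C$ computes intersection numbers. Pull-back along a surjective morphism is injective.

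**2.3. Polystable Models.** Let $X$ be smooth and projective of dimension $d$. We call a proper flat $K^\circ$-model $\mathcal X$ *polystable* if, Zariski locally along its special fiber $Y$, it is étale over a product of schemes
$$\operatorname{Spec}K^\circ[z_0,\dots,z_r]/(z_0\cdots z_r-\pi),\qquad 0\ne\pi\in K^\circ .$$
These are the strictly polystable models of [Be99]. Products of polystable models are polystable.

We use the reduction theorem in residue characteristic zero: *every proper flat model of $X$ is dominated by a polystable model of $X$.* It combines log smooth reduction over valuation rings [ATW] with polystable subdivision [ALPT], applied after a subdivision making the log structure Zariski. In particular, the polystable models of $X$ form a directed system.

**2.4. Skeletons.** We recall some facts from [Be99, §§2–5]. A polystable model has a skeleton $S(\mathcal X)\subset X^{\rm an}$ and a retraction $\rho\colon X^{\rm an}\to S(\mathcal X)$. The cells $\sigma$ of the skeleton are products of simplices $\{u_0+\dots+u_r=v(\pi)\}$, where $u_i=v(z_i)\ge0$. Let $M_\sigma$ be the lattice generated by the $du_i$ on $\sigma$.

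The cells correspond to the strata of $Y$, and $\rho^{-1}(\operatorname{relint}\sigma)$ consists of the points reducing to the stratum of $\sigma$. The closure $Y_\sigma$ of this stratum is smooth and proper of dimension $d-\dim\sigma$. We have $\sigma\subset\tau$ if and only if $Y_\sigma\supset Y_\tau$. We write $\tau\succ\sigma$ if $\sigma$ is a facet of $\tau$. The $Y_\tau$ with $\tau\succ\sigma$ form a simple normal crossing divisor $D_\sigma$ on $Y_\sigma$.

An invertible function on the generic fiber of a formal open subscheme is locally the product of a constant, a monomial in the $z_i$ and a unit. Consequently, a morphism between formal open subschemes of polystable models induces a morphism of logarithmic special fibers. It also induces a map of skeletons which is integral affine on each cell.

For the same reason, a PL function $h$ given by a vertical Cartier divisor factors through $\rho$ and is affine on cells. Let $L_h$ be the line bundle of this divisor. Conversely, an integral $\Gamma$-affine function on each cell containing $\sigma$, compatible on these cells, defines a Cartier divisor near $Y_\sigma$ and hence a line bundle on $Y_\sigma$.

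**2.5. Diagrams on the Skeleton.** Let $A^{a,b}(\sigma)$ be the space of complex-valued smooth Lagerberg forms of type $(a,b)$ on $\sigma$. Identifying $du$ with $d'u$, we have $A(\sigma)=A^{0,\bullet}(\sigma)\otimes\bigwedge M_\sigma$. The first factor is the ordinary de Rham complex of $\sigma$.

A *diagram* consists of bounded complexes $C_\sigma$ with compatible maps $C_\sigma\to C_\tau$ for $\sigma\subset\tau$. Its *Thom–Whitney complex* is $\operatorname{TW}(C)=\bigoplus_b\operatorname{TW}^b(C)$. Here $\operatorname{TW}^b(C)$ consists of the families $c_\sigma\in A^{0,b}(\sigma)\otimes C_\sigma$ such that $c_\sigma$ and $c_\tau$ agree in $A^{0,b}(\sigma)\otimes C_\tau$ whenever $\sigma\subset\tau$.

Compatible forms on the faces of a simple polytope extend to the polytope. Hence the filtration by vanishing on cells of low dimension has graded pieces $\bigoplus_\sigma A^{0,\bullet}(\sigma,\partial\sigma)\otimes C_\sigma$. It follows that each functor $\operatorname{TW}^b$ is exact. It also follows that integration over cells is a quasi-isomorphism from $\operatorname{TW}(C)$ to the cellular cochain complex $\bigoplus_\sigma C_\sigma[-\dim\sigma]$.

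## 3. Forms on a polystable model

In this section, we fix a polystable model $\mathcal X$ and attach a bidifferential algebra to it.

**Definition 3.1.** A *model form* is a family $\omega_\sigma\in A(\sigma)\otimes H(Y_\sigma)$ such that $\omega_\sigma$ and $\omega_\tau$ agree in $A(\sigma)\otimes H(Y_\tau)$ whenever $\sigma\subset\tau$. Model forms constitute an algebra $E(\mathcal X)$. The summand $A^{a,b}\otimes H^{i,j}$ has *bidegree* $(a+i,b+j)$ and *tropical weight* $a-b$.

For example, a line bundle $\mathcal L$ on $\mathcal X$ gives the $(1,1)$-form $c_1(\mathcal L)=(c_1(\mathcal L|_{Y_\sigma}))_\sigma$.

Let $G_\sigma$ be the algebra of families $g_\tau\in\bigwedge M_\tau\otimes H(Y_\tau)$, indexed by $\tau\supset\sigma$, such that $g_\tau$ and $g_{\tau'}$ agree in $\bigwedge M_\tau\otimes H(Y_{\tau'})$ for $\tau\subset\tau'$. Restricting the factor $A^{0,\bullet}(\tau)$ of $\omega_\tau$ to the faces of $\tau$ gives
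$$E(\mathcal X)=\operatorname{TW}(G).\tag{3.1.1}$$

**3.2. Logarithmic Forms.** Let $\Omega^\bullet_{\log}$ be the relative logarithmic de Rham complex of $Y$. In a chart, $\Omega^1_{\log}$ is generated by the $d\log z_i$, with one relation $\sum d\log z_i=0$ for each factor. Put
$$\Omega_\sigma^\bullet=\Omega^\bullet_{\log}\otimes\mathcal O_{Y_\sigma},\qquad W_m\Omega^p_\sigma=\Omega_\sigma^m\wedge\Omega^{p-m}_{Y_\sigma}\quad(0\le m\le p),$$
with $W_m=0$ for $m<0$ and $W_m\Omega^p_\sigma=\Omega_\sigma^p$ for $m\ge p$. This filtration is multiplicative. The exact sequences
$$0\to\Omega^1_{Y_\tau}(\log D_\tau)\to\Omega^1_\tau\to M_\tau\otimes\mathcal O_{Y_\tau}\to0$$
give residue maps $\operatorname{gr}^W_m\Omega^\bullet_\sigma\to\bigwedge^mM_\tau\otimes\Omega^{\bullet-m}_{Y_\tau}$ for $\tau\supset\sigma$. They send $d\log z_I\wedge\eta$ to $du_I\otimes\eta|_{Y_\tau}$.

**Lemma 3.3.** *The complex $\operatorname{gr}^W_m\Omega_\sigma^\bullet$ is a direct sum of complexes $\Omega^\bullet_{Y_\tau}[-m]$. The residues induce an isomorphism of algebras*
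$$\mathbb H^*(Y_\sigma,\operatorname{gr}^W\Omega_\sigma^\bullet)\cong G_\sigma .$$
*It is compatible with enlarging $\sigma$, and with the morphisms of 2.4 which are defined along all of $Y_\sigma$.*

*Proof.* Fix a vertex $o$ of $\sigma$. Near $o$, every cell $\tau'\supset\sigma$ is a unimodular orthant, with one coordinate $u_e$ for each of its edges $e$ at $o$. Thus $\bigwedge^mM_{\tau'}$ has a basis $du_\varrho$ indexed by the $m$-dimensional faces $\varrho\ni o$ of $\tau'$.

Let $\tau$ be the smallest face of $\tau'$ containing $\sigma$ and $\varrho$. Compatibility of a family $g$ says exactly that the coefficient of $du_\varrho$ in $g_{\tau'}$ is the restriction of its coefficient in $g_\tau$. So the part of $G_\sigma$ of exterior degree $m$ is $\bigoplus_{(\tau,\varrho)}H(Y_\tau)$, where $(\tau,\varrho)$ runs over the pairs obtained in this way.

The same coefficients define a map $\operatorname{gr}^W_m\Omega^\bullet_\sigma\to\bigoplus_{(\tau,\varrho)}\Omega^\bullet_{Y_\tau}[-m]$. Locally, $\Omega^\bullet_\sigma$ is the tensor product of $\Omega^\bullet_{Y_\sigma}(\log D_\sigma)$ with the exterior algebra on the $d\log z_e$ for $e\subset\sigma$. Hence this map is bijective, by the Poincaré residue isomorphism [De71, 3.1.5]. Multiplicativity and the compatibilities are clear on the generators $d\log z_I\wedge\eta$. ∎

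**3.4. The Boundary Operator.** The first differential of the spectral sequence of $W$ is an odd derivation of $G_\sigma$ of square zero. We denote it by $-\delta$. For a function $u$ as at the end of 2.4, the Čech description of this differential gives $\delta(du)=\pm c_1(L_u)$ with a universal sign. We multiply the residue on $\operatorname{gr}_m^W$ by $(\pm1)^m$ so that the sign is $+$.

Let $u_1,\dots,u_r$ be the coordinates at $o$ belonging to the edges of $\sigma$, and let $e_1,\dots,e_r$ be the dual tangent vectors of $\sigma$. For $\tau\succ\sigma$, let $n_\tau$ be the primitive vector along the remaining edge of $\tau$ at $o$, and let $\gamma_\tau\colon H(Y_\tau)\to H(Y_\sigma)$ be the Gysin map. Writing $\iota$ for contraction, we have
$$(\delta g)_\sigma=\sum_{i=1}^rc_1(L_{u_i})\,\iota(e_i)g_\sigma+\sum_{\tau\succ\sigma}\gamma_\tau\bigl(\iota(n_\tau)g_\tau|_\sigma\bigr).\tag{3.4.1}$$
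Indeed, by the proof of Lemma 3.3, $G_\sigma$ is the tensor product of $\bigwedge(du_1,\dots,du_r)$ with the first page of the weight spectral sequence of $\Omega^\bullet_{Y_\sigma}(\log D_\sigma)$. On the second factor, $\delta$ is the alternating sum of Gysin maps [De71, §3.2], [Mo]. Now (3.4.1) follows from the Leibniz rule.

We apply the right hand side of (3.4.1) to model forms in two ways. Contracting in the $d'$-variables defines $\delta'$, and contracting in the $d''$-variables defines $\delta''$. Let $d'_{\rm P},d''_{\rm P}$ be the Lagerberg differentials on each cell, and put
$$d'=d'_{\rm P}+\delta'',\qquad d''=d''_{\rm P}-\delta'.\tag{3.4.2}$$
The group $\mathrm{SL}_2(\mathbb C)$ acts on the algebra $E(\mathcal X)$ by linear substitutions of the pairs $(d'u,d''u)$. Let $J$ interchange $d'u$ and $d''u$ and act by complex conjugation on functions and on $H(Y_\sigma)$.

**Proposition 3.5.** *The operators $d',d''$ are anticommuting derivations of $E(\mathcal X)$ of square zero and of bidegrees $(1,0)$ and $(0,1)$. They are independent of the chosen vertices and commute with pull-back. Under $\mathrm{SL}_2$, the pair $(d',d'')$ transforms like $(d'u,d''u)$, and $Jd'=d''J$. For a PL function $h$ given by a vertical Cartier divisor, $d'd''h=c_1(L_h)$.*

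*Proof.* Under (3.1.1), $d''$ is the differential of $\operatorname{TW}(G,-\delta)$. Together with Lemma 3.3, this proves all assertions which concern $d''$ alone.

For $s=(s',s'')\in\mathbb C^2$, consider $s'd'+s''d''$. Its polyhedral part is built from the vector $s$, and its boundary part from contraction with the covector $\det(s,\cdot)$. Both depend $\mathrm{SL}_2$-equivariantly on $s$. Hence for $s\ne0$ this operator is conjugate to $d''$. It therefore preserves $E(\mathcal X)$, commutes with pull-back and is a derivation of square zero.

Complex conjugation changes the signs of $c_1$ and $\gamma_\tau$, so $J\delta'J=-\delta''$ and $Jd''J=d'$. The last assertion is the identity $\delta(dh)=c_1(L_h)$. ∎

For $\omega\in E^{d,d}(\mathcal X)$, the Lagerberg form $\deg\omega_\sigma$ has top degree on $\sigma$. Together with the lattice $M_\sigma$, it defines a measure on $\sigma$. Let $\mu_\omega$ be the sum of these measures over the cells of all dimensions, and let $\int_X\omega$ be its total mass. Since $Y$ is reduced, $\int_Xc_1(\mathcal L)^d$ is the degree of $\mathcal L|_X$.

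**Proposition 3.6.** *The integral vanishes on the images of $d'$ and $d''$.*

*Proof.* Let $\eta$ have type $(d,d-1)$ and put $\alpha_\tau=\deg\eta_\tau$. The Chern class terms in (3.4.1) vanish on $\eta$, because its coefficients already have top holomorphic degree. Gysin maps preserve $\deg$, so
$$\int_Xd''\eta=\sum_\tau\Bigl(\int_\tau d''_{\rm P}\alpha_\tau-\sum_{\sigma\prec\tau}\int_\sigma\iota'(n_\tau)\alpha_\tau\Bigr),$$
where $\iota'$ is contraction in the $d'$-variables. Each summand is zero by the formula of Stokes on a polytope [CLD, 1.5.7]. The case of $d'$ follows because $\mathrm{SL}_2$ acts trivially on $E^{d,d}(\mathcal X)$. ∎

## 4. Enriched forms

In this section, we regard model forms as functions, sheafify them and prove Theorem 1.2.

**4.1. Values of a Form.** For an extension field $F$ of $\mathbb C$, put $H(F)=\varinjlim H(Z)$, where $Z$ runs over the smooth proper varieties with $\mathbb C(Z)\subset F$. By resolution of singularities, this limit is filtered. Its transition maps are injective. An $F$-point of any smooth proper variety $Z'$ induces a homomorphism $H(Z')\to H(F)$.

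A *Huber point* $\xi$ of a smooth analytic space is a point $x$ together with a valuation of $\widetilde{\mathcal H}(x)$ which is trivial on $\mathbb C$. Let $\Gamma_\xi$ and $F_\xi$ be the value group and residue field of the composite valuation of $\mathcal H(x)$. Put $M_\xi=(\Gamma_\xi/\Gamma)\otimes\mathbb C$.

Suppose that the center of $\xi$ on $\mathcal X$ lies in the stratum of $\sigma$. Then $\rho(x)\in\sigma$, the values of monomials give a map $M_\sigma\to M_\xi$, and the center gives $H(Y_\sigma)\to H(F_\xi)$. The *value* of a model form $\omega$ at $\xi$ is the image
$$\omega(\xi)\in\textstyle\bigwedge(M_\xi\oplus M_\xi)\otimes H(F_\xi)$$
of $\omega_\sigma(\rho(x))$. By 2.4, values are compatible with pull-back.

For $x\in\operatorname{relint}\sigma$, the values at Huber points over $x$ determine $\omega_\sigma(x)$. Indeed, $\widetilde{\mathcal H}(x)$ is the function field of a torus over $\mathbb C(Y_\sigma)$ with character lattice $\ker(M_\sigma\to\mathbb R/\Gamma)$. A monomial valuation of maximal rank on this torus gives a point $\xi$ with $M_\xi=M_\sigma\otimes\mathbb C$ and $F_\xi=\mathbb C(Y_\sigma)$.

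**Definition 4.2.** An *enriched form* on a smooth analytic space is a function on its Huber points which is locally of the form $f^*\omega$. Here $f$ is a morphism to the analytification of a smooth projective variety $P$, and $\omega$ is a model form on a polystable model $\mathcal P$ of $P$.

Using products of the varieties $P$, we see that enriched forms constitute a sheaf $\mathcal E$ of bigraded algebras with functorial pull-backs.

Every smooth analytic space is locally isomorphic to an open subset of $T^{\rm an}$ for a smooth projective variety $T$. This follows from the description of étale germs [Be93, 3.4.1], Krasner's lemma and resolution of singularities.

**Lemma 4.3.** *Let $U\subset T^{\rm an}$ be open, let $x\in U$, and let $f\colon U\to P^{\rm an}$ and $\mathcal P$ be as above. There are a polystable model $\mathcal T$ and a PL function $h\ge0$, given by a vertical Cartier divisor on $\mathcal T$, such that $h(x)>1$ and $\{h>0\}\subset U$. They can be chosen so that $f$ extends to a morphism to the completion of $\mathcal P$ on a formal open subscheme containing every $Y_\sigma$ with $h|_\sigma\ne0$.*

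*Proof.* Choose a strictly affinoid neighbourhood $V\subset U$ of $x$. The $\mathbb Q$-PL functions are dense in the continuous functions and closed under maxima. So there is a PL function $h\ge0$ with $h(x)>1$ which vanishes outside $V$.

By Raynaud's theory of formal models and 2.3, there is a polystable model on which $h$ is given by a divisor, $V$ is the generic fiber of a formal open subscheme $\mathfrak V$, and $f$ extends to $\mathfrak V$. If $h|_\sigma\neq0$, then $h>0$ on the relative interior of each cell containing $\sigma$. Hence all points reducing to $Y_\sigma$ lie in $V$, and $Y_\sigma\subset\mathfrak V$. ∎

**Proposition 4.4.** *The operators $d',d'',J$ and the action of $\mathrm{SL}_2$ are well defined on $\mathcal E$ and commute with pull-back. For a smooth projective variety $T$, we have*
$$\mathcal E(T^{\rm an})=\varinjlim_{\mathcal T}E(\mathcal T).$$

*Proof.* The involution and the group act on values. For the differentials, it suffices to show that $f^*\omega=0$ implies $f^*d'\omega=f^*d''\omega=0$. In the situation of Lemma 4.3, $f^*\omega$ is given over $\{h>0\}$ by a compatible family indexed by the cells with $h|_\sigma\ne0$. By Lemma 3.3, the forms $f^*d'\omega$ and $f^*d''\omega$ are obtained from this family by (3.4.2). If $f^*\omega=0$, then the family is zero by 4.1, as required.

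Let $\chi\ge0$ be a smooth function on $\mathbb R$ which is $0$ near $0$ and $1$ on $[1,\infty)$. Then $\chi(h)f^*\omega$ extends by zero to an element of $E(\mathcal T)$. Given a global enriched form, we cover $T^{\rm an}$ by finitely many sets $\{h_i>1\}$ of this kind and pass to a common model. The partition of unity $\chi(h_i)/\sum_j\chi(h_j)$ shows that the form is a model form. ∎

**Proposition 4.5.** *Every enriched $(d,d)$-form on a smooth separated space of pure dimension $d$ defines a measure, locally equal to the measure $\mu_\omega$ of Section 3. The resulting integral satisfies the formula of Stokes.*

*Proof.* By the last proof, the form is locally a model form on some $T$. We have to show that its measure is independent of this presentation. So let $f$ in Lemma 4.3 be an open immersion. We work over $\{h>0\}$.

A point lies on the skeleton if and only if the graded reductions of the chart coordinates have transcendence degree $d$. At a point of $\operatorname{relint}\sigma$, the graded residue field is generated over that of $K$ by $\mathbb C(Y_\sigma)$ and by algebraically independent monomials forming a basis of $M_\sigma$. By the description of units in 2.4, we get $f^{-1}S(\mathcal P)\subset S(\mathcal T)$.

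Let $\sigma'$ be a cell of $\mathcal T$ whose relative interior is sent to $\operatorname{relint}\sigma$ by the map of skeletons. It carries mass for $f^*\omega$ only if $\sigma'\to\sigma$ is injective and $Y_{\sigma'}\to Y_\sigma$ is generically finite. These conditions force $\dim\sigma'=\dim\sigma$. By the criterion above, they hold exactly when $f$ maps $\sigma'$ onto a full-dimensional piece of $\sigma$. Such pieces cover the relevant part of $\sigma$ up to measure zero.

On these cells, the extension of graded residue fields has degree $[M_{\sigma'}:M_\sigma]\cdot[\mathbb C(Y_{\sigma'}):\mathbb C(Y_\sigma)]$. Since $f$ is an open immersion, both factors are $1$. So the measures agree. The formula of Stokes follows from Proposition 3.6 by a partition of unity. ∎

**Proposition 4.6.** *On a smooth space, the weakly smooth forms are a differential subalgebra of $\mathcal E$. The inclusion respects pull-backs and integrals.*

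*Proof.* We work on a strictly affinoid neighbourhood $V\subset T^{\rm an}$ with a harmonic tropicalization $h=(h_1,\dots,h_n)$. Extend the $h_i$ to PL functions on $T^{\rm an}$. Choose a polystable model on which they are given by divisors and on which $V$ comes from a formal open subscheme $\mathfrak V$.

For a Lagerberg form $\alpha$ on $\mathbb R^n$, we send $h^*\alpha$ to the family $((h|_\sigma)^*\alpha\otimes1)_\sigma$. The set $h(V)$ is the union of the images of the cells of $\mathfrak V$. So the family vanishes on these cells if and only if $\alpha$ vanishes on $h(V)$. By 4.1, we get a well-defined injective homomorphism on stalks, and it respects pull-backs.

Over the interior of $V$, harmonicity says that the bundles $L_{h_i}|_{Y_\sigma}$ are numerically trivial [GJR, §7]. Their Chern classes in $H(Y_\sigma)$ therefore vanish, and $d'd''h_i=0$ by Proposition 3.5. The Leibniz rule now shows that the inclusion commutes with $d'$ and $d''$.

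In a chart, $h$ is an integral affine function of the $v(z_i)$. The tropical skeleton of $(z_i)$ is the skeleton of the chart, with multiplicity one on each $d$-dimensional cell [GJR, §§3–4]. Hence both integrals are given by $\sum_{\dim\sigma=d}\int_\sigma(h|_\sigma)^*\alpha$. ∎

**4.7. Arbitrary Spaces.** For a good strictly analytic space $X$, an *enriched form* is a family of enriched forms on all smooth spaces mapping to $X$, compatible with pull-back. This defines a sheaf with pull-backs, and nothing changes for smooth $X$. To finish the proof of Theorem 1.2, we show that a non-zero weakly smooth form stays non-zero on some smooth space.

We may assume that $X$ is strictly affinoid and that the form is $h^*\alpha$ for a smooth tropicalization $h$, where $\alpha$ is nowhere zero on an open part $O$ of a face of $h(X)$. Descend $X$ and $h$ to $X_0$ over a complete algebraically closed subfield $K_0$ with countable value group $\Gamma_0\ne0$. Choose $u\in O$ such that every $(\mathbb Z,\Gamma_0)$-hyperplane through $u$ contains $O$.

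The fiber $h^{-1}(u)$ has a rational point over an extension of $K_0$ with the same residue field. Its image $x\in X_0$ is an interior point [Be90, 2.5.2], and it is a smooth point of its reduced Zariski closure. The image under $h$ of a strictly affinoid neighbourhood of $x$ in this smooth locus is a $(\mathbb Z,\Gamma_0)$-polytopal set containing $u$. It therefore contains a neighbourhood of $u$ in $O$. Base change to $K$ gives the required smooth space.

## 5. Comparison with limit mixed Hodge structures

In this section, we show that one polystable model suffices to compute $H_{\mathcal E}(X)$, and we prove parts (1)–(4) of Theorem 1.4. Sheaves on complex varieties are taken in the classical topology.

**5.1. Spreading Out.** Let $B$ be a smooth complex variety and let $\Delta=\{t_1\cdots t_k=0\}$ be a simple normal crossing divisor whose components pass through a point $b_0$, with $k\geq1$. A *polystable family* is a proper morphism $\varphi\colon\mathcal X_B\to B$ which is smooth and projective over $B\setminus\Delta$ and has charts as in 2.3, with each $\pi$ a unit times a monomial in the $t_j$. We shrink $B$ around $b_0$ freely.

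Choose a coefficient field $\mathbb C\subset K^\circ$. Finitely many polystable models, morphisms and line bundles are defined over a finitely generated $\mathbb C$-subalgebra of $K^\circ$. By resolution of singularities, they come from polystable families through a dominant morphism $\operatorname{Spec}K^\circ\to B$ centered at $b_0$. We may assume that the given dominations of models are isomorphisms over $B\setminus\Delta$, and that the given generically ample bundles are relatively ample there.

The fiber at $b_0$ is $Y$, with the same complex $\Omega^\bullet_{\log}$. Put
$$H^n_{\lim}=\mathbb H^n(Y,\Omega^\bullet_{\log}),$$
and let $F$ be its Hodge filtration.

The morphism $\varphi$ is proper, log smooth and exact. By [IKN, Corollary 7.2], its relative logarithmic Hodge–de Rham spectral sequence degenerates at the first page, whose terms are locally free. In particular they commute with base change, so
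$$\dim\operatorname{gr}^p_FH_{\lim}^{p+q}=\dim_KH^q(X,\Omega_X^p).\tag{5.1.1}$$
Moreover, $H^n_{\lim}$ is the fiber at $b_0$ of the logarithmic Gauss–Manin bundle. Let $R_j$ be the value at $b_0$ of its residue along $t_j=0$.

**5.2. The Weight Filtration.** Let $C_\sigma$ be the complex of global sections of the Dolbeault resolution of $\Omega^\bullet_\sigma$. Smooth functions are flat over holomorphic functions, so $C_\sigma$ inherits $W$ and computes the hypercohomology of its graded pieces. Put
$$C=\operatorname{TW}(C_\bullet),\qquad W_mC=\bigoplus_b\operatorname{TW}^b(W_{m+b}C_\bullet).$$
This is a filtered differential algebra.

The cellular complex of the sheaves $\Omega^p_\sigma$ resolves $\Omega^p_{\log}$. Indeed, locally it is a tensor product of the usual resolutions for normal crossing divisors. By 2.5, we get $H^n(C)=H^n_{\lim}$. Let $W_{n+m}H^n_{\lim}$ be the image of $H^n(W_mC)$.

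By Lemma 3.3, (3.1.1) and the exactness of $\operatorname{TW}^b$, *the first page of the spectral sequence of $(C,W)$ is the differential algebra $(E(\mathcal X),d'')$.* The part coming from $\operatorname{gr}^W_mC$ is the part of tropical weight $m$.

**Proposition 5.3.** *For a polystable family, $W$ and $F$ underlie a mixed Hodge structure on $H^n_{\lim}$. Cup products and pull-backs along morphisms of families over $B$ are morphisms of mixed Hodge structures. There is a natural isomorphism of algebras*
$$H(E(\mathcal X),d'')\cong\operatorname{gr}^WH_{\lim},$$
*which sends bidegree $(p,q)$ and tropical weight $m$ to $\operatorname{gr}_F^p\operatorname{gr}^W_{p+q+m}H^{p+q}_{\lim}$.*

*Proof.* Restrict the divisorial log structure of $\mathcal X_B$ to $Y_\sigma$. Let $\mathcal N_\sigma$ be its group completion modulo the subgroup generated by $t_1,\dots,t_k$. It is an extension by $\mathcal O^\times$ of a sheaf $\underline M$ with stalk $M_\tau$ on the stratum of $\tau$.

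The complex
$$\exp(2\pi i\,\cdot)\colon\mathcal O_{Y_\sigma}\longrightarrow\mathcal N_\sigma\otimes\mathbb Q$$
has cohomology $\mathbb Q$ in degree $0$ and $\underline M_{\mathbb Q}$ in degree $1$. Let $\mathcal K_\sigma$ be its graded symmetric algebra over $\mathbb Q$, with $1\in\mathcal O$ identified with the unit. Then $\mathcal H^m(\mathcal K_\sigma)=\bigwedge^m\underline M_{\mathbb Q}$.

The identity on $\mathcal O$ and $(2\pi i)^{-1}d\log$ on $\mathcal N_\sigma$ define a homomorphism $\mathcal K_\sigma\otimes\mathbb C\to\Omega_\sigma^\bullet$. By the decomposition in Lemma 3.3, it is a filtered quasi-isomorphism from the canonical filtration to $W$. The graded pieces are sums of the pure Hodge complexes $\mathbb Q_{Y_\tau}(-m)[-m]$.

We have thus obtained cohomological mixed Hodge complexes, functorially and multiplicatively. Their cellular complex, with the diagonal filtration, is again such a complex. Its cohomology carries a mixed Hodge structure, and its weight spectral sequence degenerates at the second page [De74, §8.1].

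By 2.5 applied to the diagram $G$, integration over cells identifies the spectral sequence of $(C,W)$ with this one from the second page on. This gives the isomorphism, which is multiplicative because $C$ is a filtered algebra. Finally, $A^{a,b}\otimes H^{i,j}$ contributes in Hodge type $(a+i,a+j)$. This gives the assertion on degrees. ∎

Let $N\in\mathfrak{sl}_2$ be the derivation of $E(\mathcal X)$ with $N(d'u)=d''u$ which kills $d''u$, functions and cohomology classes. It commutes with $d''$ and lowers the tropical weight by $2$.

**Lemma 5.4.** *Each $R_j$ is a morphism $H^n_{\lim}\to H^n_{\lim}(-1)$ of mixed Hodge structures. The operator $\sum_jv(t_j)R_j$ induces $\pm N$ on $\operatorname{gr}^WH^n_{\lim}$.*

*Proof.* Fix $0\neq a\in\mathbb R^k$. Restrict the absolute logarithmic de Rham complex of $\mathcal X_B$ to $Y$, send the holomorphic one-forms of $B$ to zero, and send $d\log t_j$ to $a_j\theta$ for a symbol $\theta$. We get an exact sequence
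$$0\to\theta\wedge\Omega_{\log}^{\bullet-1}\to\widetilde\Omega^\bullet\to\Omega^\bullet_{\log}\to0 .$$
By the definition of the Gauss–Manin connection, its connecting map is $R=\sum a_jR_j$. Thus $RF^p\subset F^{p-1}$. If $R=R_j$, the sequence has a rational structure, obtained by not dividing out $t_j$ in the definition of $\mathcal N_\sigma$.

Define $W$ on $\widetilde\Omega^\bullet$ as in 3.2, counting $\theta$ as a logarithmic form. The construction of 5.2 gives a filtered complex $\widetilde C$ and exact sequences
$$0\to\theta W_{m-1}C\to W_m\widetilde C\to W_mC\to0 .$$
The proof of Lemma 3.3 and 3.4 identify the analogue $\widetilde G_\sigma$ of $G_\sigma$ with the differential algebra $\bigwedge(\theta)\otimes G_\sigma$, where $\delta\theta=0$. This identification uses the vertex $o$. It follows that the first pages form an exact sequence $0\to\theta E\to\widetilde E\to E\to0$.

Let $c\in W_mC$ be a cocycle with class $\omega\in E$, and choose a lift $\widetilde\omega\in\widetilde E$ of the same weight. We can lift $c$ to $\widetilde c\in W_m\widetilde C$ so that its image in $\operatorname{gr}_m^W\widetilde C$ is a cocycle representing $\widetilde\omega$. Then $d\widetilde c=\theta c'$ with $c'\in W_{m-2}C$, and the class of $\theta c'$ in $\widetilde E$ is $d''\widetilde\omega$. Hence $R$ lowers $W$ by $2$, which proves the first assertion. We also see that $\operatorname{gr}^WR$ is the connecting map of the sequence of first pages.

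Now take $a_j=v(t_j)$. The relation in a chart becomes $\sum_id\log z_i=v(\pi)\theta$. So residues along $Y_\tau$ take values in the exterior algebra of the space of affine functions on $\tau$, with $\theta$ corresponding to the constant $1$. Write $[u]$ for the element given by an affine function $u$. We define a multiplicative section $s\colon E\to\widetilde E$ by
$$s(d'u)=[u]-u\,\theta .$$
At $x\in\sigma$, it differs from the section given by $o$ by the substitution $[u_i]\mapsto[u_i]-u_i(x)\theta$ for $i\le r$. As $\delta\theta=0$, it commutes with $\delta$. On the other hand, $d''_{\rm P}s(d'u)=\theta\wedge d''u$. Thus $d''s-sd''=\theta N$. This proves the second assertion, up to the sign introduced in 3.4. ∎

**5.5. Passing to the Limit.** By Lemma 5.4, the $R_j$ are nilpotent. The eigenvalues of a residue are constant along its divisor. So the logarithmic Gauss–Manin bundles are the canonical extensions of unipotent local systems on $B\setminus\Delta$. Canonical extension of such local systems is a tensor functor [De70, II.5]. Hence a horizontal map between tensor constructions on these bundles which is bijective over $B\setminus\Delta$ is bijective at $b_0$. If it is a morphism of mixed Hodge structures there, then it is also bijective on $\operatorname{gr}^W$.

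**Theorem 5.6.** *For every polystable model $\mathcal X$ of $X$, the inclusion $E(\mathcal X)\subset\mathcal E(X^{\rm an})$ is a quasi-isomorphism for $d''$. Hence*
$$H^{p,q}_{\mathcal E}(X)\cong\operatorname{gr}^p_F\operatorname{gr}^WH^{p+q}_{\lim},$$
*compatibly with products and pull-backs.*

*Proof.* Spread out a domination $\mathcal X'\to\mathcal X$ as in 5.1. It is an isomorphism over $B\setminus\Delta$. By 5.5 and Proposition 5.3, the map $E(\mathcal X)\to E(\mathcal X')$ is a quasi-isomorphism. Now apply Proposition 4.4. ∎

*Proof of Theorem 1.4(1)–(4).* Part (1) follows from Theorem 5.6 and (5.1.1).

Apply 5.5 to Poincaré duality on the smooth fibers. This shows that the product pairing into the line $H^{d,d}_{\mathcal E}(X)$ is perfect. The integral is defined on this line by Proposition 3.6. It is non-zero on $c_1(\mathcal L)^d$ for a model $\mathcal L$ of an ample bundle. This proves (2).

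For (3), apply 5.5 to the Künneth map of the product of two polystable families.

For (4), choose $\mathcal X$ so that $L$ extends to a line bundle $\mathcal L$. The form $c_1(\mathcal L)$ is closed, and its class $c_1(L)$ does not depend on $\mathcal L$ by Proposition 3.5. The relative Chern class of $\mathcal L$ is a horizontal section of the Gauss–Manin bundle. At $b_0$ it is the image of $c_1(\mathcal L|_Y)\in H^2(Y,\mathbb Q(1))$. This image lies in $F^1\cap W_2$, and its leading term is the model form $c_1(\mathcal L)$. Apply 5.5 to the hard Lefschetz isomorphism on the smooth fibers. ∎

## 6. Monodromy and the $d'd''$-lemma

Let $X$ be a smooth projective variety. We denote by $H_w$ the part of $H_{\mathcal E}(X)$ of tropical weight $w$.

**Theorem 6.1.** *For every $w\ge0$, the map $N^w\colon H_w\to H_{-w}$ is bijective.*

*Proof.* By Theorem 5.6 and Lemma 5.4, we have to show that $W$ is the monodromy filtration of $\sum v(t_j)R_j$ on $H^n_{\lim}$, centered at $n$. For a polarized variation of Hodge structure with unipotent monodromy, the monodromy filtration of $\sum a_jR_j$ is independent of $a\in\mathbb R^k_{>0}$ [CK]. So it is enough to consider $R=\sum R_j$.

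Restricting the family to a general smooth curve through $b_0$ does not change $H_{\lim}$ or $W$, and it turns $R$ into the residue. After a ramified base change, the restricted family is dominated by a projective semistable family with special fiber $Y'$. By 5.5, this again does not change $H_{\lim}$ or $W$.

The local invariant cycle theorem [Cl] says that $\ker R$ is the image of $H^n(Y',\mathbb C)$. This map factors through the cohomology of $\operatorname{TW}(W_0C_\bullet)\subset W_0C$. Therefore
$$\ker(R|H^n_{\lim})\subset W_nH^n_{\lim}.\tag{6.1.1}$$

We conclude by Deligne's tensor square argument [De80, 1.8.4]. Since $R$ is a morphism of mixed Hodge structures, its kernel commutes with $\operatorname{gr}^W$. Decompose $\operatorname{gr}^WH^n_{\lim}$ into graded Jordan strings, and let $c$ be the average weight of one string. The tensor square of this string contains a non-zero vector of weight $2c$ killed by $R$. By the Künneth formula and (6.1.1) for $X\times X$, we get $c\le n$.

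The dual string in degree $2d-n$ has average weight $2d-c$, so the same argument gives $c\ge n$. Thus all strings are centered at $n$, as claimed. ∎

The deduction of the $d'd''$-lemma is formal. We follow the argument for the symplectic $d\delta$-lemma, due to Mathieu, Yan, Merkulov and Guillemin (see [Ya], [Me]).

*Proof of Theorem 1.4(5).* Put $\mathsf E=\mathcal E(X^{\rm an})$. It is a direct sum of irreducible representations of $\mathrm{SL}_2$ of bounded dimension, and its weights are the tropical weights. Let $N^*$ be the raising operator. By Proposition 3.5,
$$[N,d']=d'',\qquad[N^*,d'']=d',\qquad[N,d'']=[N^*,d']=0 .$$
The following subspaces are subrepresentations:
$$\mathsf Z=\ker d'\cap\ker d'',\qquad\mathsf B=\ker d'd'',\qquad\mathsf B'=\mathsf Z+d'\mathsf E+d''\mathsf E\subset\mathsf B.$$

We first show that $\ker d''=\mathsf Z+d''\mathsf E$. By Theorem 6.1, the cohomology is generated under $N$ by classes $[\alpha]\in H_w$ with $w\ge0$ and $N^{w+1}[\alpha]=0$. Write $N^{w+1}\alpha=d''\beta$ with $\beta$ of weight $-w-1$, and $\beta=N^{w+1}\gamma$ with $\gamma$ of weight $w+1$.

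Then $\alpha-d''\gamma$ is $d''$-closed, has weight $w$ and is killed by $N^{w+1}$. So it is killed by $N^*$, and hence by $d'=[N^*,d'']$. This proves the claim. By symmetry, $\ker d'=\mathsf Z+d'\mathsf E$.

Next we show $\mathsf B=\mathsf B'$ by descending induction on highest weights. Let $\beta\in\mathsf B$ be a highest weight vector of weight $w$. The form $d'\beta$ is $d''$-closed of weight $w+1$, and
$$N^{w+1}d'\beta=(w+1)\,d''N^w\beta .$$
By Theorem 6.1, we have $d'\beta=d''\gamma$ with $\gamma$ of weight $w+2$. Then $\gamma\in\mathsf B$, so $\gamma\in\mathsf B'$ by induction. Hence $d'\beta\in d'd''\mathsf E$, and $\beta\in d''\mathsf E+\ker d'=\mathsf B'$.

If $\alpha=d'\beta+d''\gamma$ lies in $\mathsf Z$, then $\beta,\gamma\in\mathsf B=\mathsf B'$, and so $\alpha\in d'd''\mathsf E$. This is the $d'd''$-lemma. We have also shown that $H_{\mathcal E}(X)=\mathsf Z/d'd''\mathsf E$. The involution $J$ acts on this quotient and interchanges the two degrees. ∎

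## 7. Curves and abelian varieties

**7.1. Curves.** For a smooth projective curve of genus $g$, Theorem 1.4 gives the diamond $(1,g,g,1)$. The cohomology of weakly smooth forms injects into $H_{\mathcal E}$, since its pairing is perfect [GJR2] and is preserved by the inclusion. So the diamond $(1,b,b,1)$ is that of a subalgebra.

**Remark 7.2.** An elliptic curve with good reduction has a contractible analytification and $h^{0,1}=1$. Hence no fine resolution of a constant sheaf can compute this Hodge number. The $d''$-closed enriched functions are locally constant, so the local Poincaré lemma fails for $\mathcal E^{0,\bullet}$.

Let $A$ be an abelian variety of dimension $g$, and let $M$ be the character lattice of the torus in its Raynaud extension. For $u\in M$, the canonical tropicalization gives a harmonic function $h_u$, defined locally on $A^{\rm an}$ up to a constant [GJR, §16]. In [GJR, §1], it is left open whether the resulting map from $\bigwedge^pM_{\mathbb R}\otimes\bigwedge^qM_{\mathbb R}$ to Dolbeault cohomology is bijective. For enriched forms, the answer is as follows.

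**Corollary 7.3.** *The algebra $H_{\mathcal E}(A)$ is the exterior algebra on $H^{1,0}_{\mathcal E}(A)\oplus H^{0,1}_{\mathcal E}(A)$, and both summands have dimension $g$. The maps $\bigwedge^pM_{\mathbb C}\otimes\bigwedge^qM_{\mathbb C}\to H^{p,q}_{\mathcal E}(A)$ are injective. They are all bijective if and only if $A$ is totally degenerate.*

*Proof.* The first assertion follows from 5.5 applied to the cup product maps $\bigwedge^nH^1\to H^n$. For $0\ne u\in M_{\mathbb C}$, the forms $d'h_u$ and $d''h_u$ are non-zero and closed under both differentials. They have total degree one, so they are not $d''$-exact by Theorem 1.4(5). Hence $M_{\mathbb C}$ injects into both summands. It fills them exactly when $\operatorname{rank}M=g$. ∎

## 8. An obstruction in positive residue characteristic

In this section, $K$ is complete, algebraically closed and non-trivially valued, of positive residue characteristic.

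**Proposition 8.1.** *Let $X$ be a surface with a smooth projective model whose special fiber is $Y$. To the very ample line bundles $L$ on $Y$, one can attach $d''$-closed smooth $(1,1)$-forms $\omega_L$ on $X^{\rm an}$ such that $\int_X\omega_L\wedge\omega_{L'}=L\cdot L'$.*

The line bundles are not assumed to lift to $X$.

*Proof.* Let $i\colon Y\to\mathbb P^n$ be the embedding given by $L$, and let $x\in X^{\rm an}$. Lifting the affine coordinates of $i(\operatorname{red}x)$ to $\mathcal O_{X^{\rm an},x}$ gives a morphism $f=[1:f_1:\dots:f_n]$ near $x$, after reordering coordinates.

The condition that $(\mathrm{id},f)$ reduces into the graph of $i$ is open, and it holds at $x$. So on a neighbourhood of $x$, the residue of the PL function $\log\max(1,|f_1|,\dots,|f_n|)$ at every point is the pull-back of $L$.

We obtain a finite open covering $(U_j)$ with such functions $h_j$. The differences $h_j-h_l$ have trivial residues. They are therefore locally of the form $\log|g|$ for invertible functions $g$ [GJR, §6]. Choose a smooth partition of unity $(\chi_l)$ and put
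$$g_j=\sum_l\chi_l(h_j-h_l),\qquad\psi=\sum_l\chi_lh_l .$$
The $g_j$ are smooth and $g_j-g_l=h_j-h_l$. Hence the forms $d'd''g_j$ glue to a closed smooth form $\omega_L$. As currents, $\omega_L+d'd''\psi=d'd''h_j$ on $U_j$.

All these functions are locally approximable in the sense of [CLD, §5.6]. Integration by parts shows that $\int\omega_L\wedge\omega_{L'}$ is the total mass of the measure given locally by $d'd''h_j\wedge d'd''h'_j$. By [CLD, §6.9], this measure is discrete, and its mass at a point is the intersection number of the two residues there. That number is $L\cdot L'$ at the unique point reducing to the generic point of $Y$. At all other points it is zero, because the residues are pulled back from a variety of dimension less than two. ∎

*Proof of Theorem 1.6.* Lift a supersingular elliptic curve over the residue field to $K^\circ$, and let $X$ be the square of its generic fiber. The endomorphism ring of the supersingular curve has rank $4$. So the Néron–Severi group of the special fiber $Y$ has rank $6$.

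Choose very ample bundles $L_1,\dots,L_6$ whose classes form a rational basis. Their intersection matrix is invertible. By Proposition 8.1, it is the matrix $(\int\omega_{L_i}\wedge\omega_{L_j})$. The assumed formula of Stokes makes this pairing well defined on $H^{1,1}(F)$. Hence the six classes $[\omega_{L_i}]$ are linearly independent, whereas $h^{1,1}=4$ for an abelian surface. ∎
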